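\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\begin{document}

\title{Vitushkin's theorem for analytic functions of any number of variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $n\geq3$ an entire function of $n$ variables is exhibited which is not, on any open set, a finite superposition of $C^{2n}$ functions of $n-1$ variables. The reason is that every analytic function with such a representation satisfies an algebraic differential equation. The Vitushkin--Henkin theorem on linear superpositions is also extended to all dimensions, for $C^{2n}$ inner functions.
\end{abstract}

\section{Introduction}

Hilbert's thirteenth problem was among the first questions on which metric entropy was tested. Hilbert \cite{Hil} observed that some analytic functions of three variables cannot be built, by finitely many substitutions, from analytic functions of two. Arnold \cite{Arn} and Kolmogorov \cite{Kol} showed that continuous functions of two variables always suffice. Between these facts lies Vitushkin's theorem \cite{V1} (Theorem \ref{vit} below): if $n/r>m/k$, then some $C^{r}$ function of $n$ variables is not a superposition of $C^{k}$ functions of $m$ variables. Kolmogorov explained it by comparing the $\varepsilon$-entropies $\varepsilon^{-n/r}$ and $\varepsilon^{-m/k}$ of the two unit balls; see \cite{KT}. Entropy estimates have since become very precise, as in the work of Edmunds and Netrusov \cite{EN}, who recall this application. However, the comparison says nothing about analytic functions, whose entropy is far too small. Hilbert's count of Taylor coefficients fails too, because the number of derivatives it requires grows with the length of the superposition. Kolmogorov conjectured that some analytic functions are nevertheless not superpositions of continuously differentiable functions of fewer variables; see \cite{VH}, \cite{V3}.

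In this paper we prove this in every dimension $n\geq3$, with $C^{2n}$ in place of $C^{1}$. No restriction is placed on the length or the form of the superposition. More precisely, we show that an analytic function of $n$ variables which is a superposition of $N$ functions of $n-1$ variables, each of class $C^{2n}$, satisfies an algebraic differential equation whose order is bounded in terms of $n$ and $N$. Thus for $m<n$ and $k\geq2n$ the condition $n/r>m/k$ can be removed from Vitushkin's theorem altogether.

The constituent functions are eliminated one by one, by differentiation along their level curves. Each differentiation costs a derivative, and the main task is to get it back. The new derivatives enter through a linear functional equation, and we show that if such an equation has a measurable solution, then on a set of positive measure it has another solution which is as regular as its coefficients (Lemma \ref{lift}). These substitutes need not be derivatives of anything, but they serve equally well for the elimination.

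For superpositions of analytic or $C^{\infty}$ functions the existence of a differential equation is classical; see \cite{Ost} and, for a recent account, \cite{FKF}. At finite smoothness the closest earlier results concern linear superpositions $\sum p_{j}\,\varphi_{j}\circ q_{j}$, in which $p_{j}$ and $q_{j}$ are fixed beforehand. They are due to Vitushkin and Henkin \cite{V2}, \cite{Hen}, \cite{VH} for $n=2$ and to Fridman \cite{Fri} for $n=3$. From \cite{VH} we take the idea of passing to a subset on which such sums form a closed space. Integration over a parameter is a standard source of regularity for functional equations \cite{Jar}, and Lemma \ref{chain} is a finite-smoothness variant of the iterated-map argument of \cite{CNSW}. We do not reach the class $C^{1}$: the $2n$ derivatives are needed to form Lie brackets. Nor does the method say anything about algebraic functions, all of which satisfy algebraic differential equations.

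\section{Preliminaries}

\subsection{Background}

Throughout, $n\geq3$, functions are real-valued, and $|S|$ is the Lebesgue measure of $S$. All sets and functions are measurable, and relations between them are understood almost everywhere. The letters $c,C$ denote positive constants.

A function $f$ on an open set $\Omega\subset\mathbb{R}^{n}$ is a \emph{superposition of $N$ functions of $m$ variables of class $C^{k}$} if there is a list
\[
u_{1}=x_{1},\ \dots,\ u_{n}=x_{n},\ u_{n+1},\ \dots,\ u_{n+N}=f
\]
of functions on $\Omega$ such that $u_{n+i}=g_{i}\circ q_{i}$. Here the $m$ components of $q_{i}$ are earlier members of the list, and $g_{i}$ is $C^{k}$ on an open subset of $\mathbb{R}^{m}$ containing $q_{i}(\Omega)$. Functions of fewer variables are included, and so, when $m\geq2$, are sums and products. Vitushkin's theorem, which we shall not use, reads as follows.

\begin{theorem}
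\label{vit} Let $k,m,r$ be positive integers with $n/r>m/k$. Then there is a $C^{r}$ function on the unit cube of $\mathbb{R}^{n}$ which is not a finite superposition of $C^{k}$ functions of $m$ variables.
\end{theorem}

Let $q_{j}:\Omega\rightarrow\mathbb{R}^{n-1}$, $j\in\mathcal{N}=\{1,\dots,N\}$, be $C^{2n}$ submersions, not necessarily distinct. Define the vector field $X_{j}$ by letting $X_{j}u$ be the Jacobian determinant of $(q_{j},u)$. It is nowhere zero and $X_{j}q_{j}=0$. For non-empty $J\subset\mathcal{N}$ let $\Delta_{J}^{s}(z)$ be the span of the values at $z$ of the brackets
\[
[X_{j_{1}},[X_{j_{2}},\dots,X_{j_{l}}]\dots],\qquad 1\leq l\leq s,\quad j_{1},\dots,j_{l}\in J.
\]
The family $(q_{j})$ is \emph{regular} if $\dim\Delta_{J}^{s}$ is constant for every $J$ and every $s\leq n$. By semicontinuity of rank, any family is regular on some non-empty open subset. Omitting or repeating members preserves regularity.

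For a regular family, $\Delta_{J}:=\Delta_{J}^{n-1}$ is an involutive distribution of class $C^{n+1}$. This is clear if $\dim\Delta_{J}^{1}=1$. Otherwise $\Delta_{J}^{s}=\Delta_{J}^{s+1}$ for some $s\leq n-1$. This distribution is invariant under bracketing with the $X_{j}$, $j\in J$, so it equals $\Delta_{J}$ and is involutive by the Jacobi identity.

Fix a regular family and a point $z_{0}\in\Omega$. By the Frobenius theorem there are $C^{n+1}$ coordinates $(w_{J},y_{J})$ near $z_{0}$ with $\Delta_{J}=\ker dw_{J}$. For $J=\{j\}$ we take $w_{J}=q_{j}$ and write $j$ for $J$. Let $U$ be a small ball centred at $z_{0}$. The sets $U\cap\{w_{J}=t\}$ are the \emph{$J$-leaves}; if $I\subset J$, each $I$-leaf lies in a $J$-leaf. Lebesgue measure on $U$ equals $\int\mu_{t}\,dt$, where $\mu_{t}$ is a measure on the leaf $t$ comparable with $dy_{J}$. (If $\Delta_{J}=\mathbb{R}^{n}$, there is one leaf and $dt$ is a unit mass.) For a function $u$ on $U$ put
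\[
A_{J}u(z)=\int u\,d\mu_{w_{J}(z)}.
\]

An operator which commutes with multiplication by bounded functions of $w_{J}$ acts on the $J$-leaves separately, and its spectral data on the leaf $t$ are measurable in $t$. This applies to $A_{I}$ for $I\subset J$, which is positive, symmetric and bounded on every $L_{p}(\mu_{t})$, uniformly in $t$. A \emph{$J$-word} of length $m\geq0$ is a product $A_{I_{1}}\cdots A_{I_{m}}$ with non-empty $I_{a}\subset J$. It \emph{has $M$ blocks} if it can be cut into $M$ consecutive pieces, in each of which the sets $I_{a}$ cover $J$.

Finally, let $\|\cdot\|_{2,1}$ be the norm of the Sobolev space $W^{2,1}$. A continuous function $u$ on an open set $V\subset\mathbb{R}^{m}$ will be called \emph{tame} if, for each $\zeta\in C_{c}^{\infty}(V)$, there are $u_{a}\in C_{c}^{2}(\mathbb{R}^{m})$ such that
\begin{equation}
\|\zeta u-u_{a}\|_{\infty}\leq a,\qquad\|u_{a}\|_{2,1}\leq Ca^{-1/2}\qquad(0<a\leq1).\label{tame}
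\end{equation}
The $u_{a}$ may be supported in any given neighbourhood of the support of $\zeta$.

\subsection{Preparatory results}

We begin with two facts about integration over leaves.

\begin{lemma}
\label{chain} There is $M=M(n,N)$ with the following property. Given $\ell$, if $U$ is small enough, then every $J$-word $W$ of length at most $\ell$ which has $M$ blocks satisfies $Wu\leq CA_{J}u$ for all $u\geq0$.
\end{lemma}

\begin{proof}
First let $W$ have $n^{2}$ blocks. Put $\delta=\operatorname{diam}U$ and let $\phi_{I,y}$ be translation by $y$ in the coordinates $y_{I}$. If $z'$ is obtained from $z\in U$ by following at most $N$ of the fields $X_{j}$, $j\in I$, for times at most $\delta$, then
\[
A_{I}u(z)\leq C\int_{|y|\leq C\delta}u(\phi_{I,y}z')\,dy,
\]
where $u\geq0$ is extended by zero. We insert in this way one flow along each $X_{j}$, $j\in J$, in each block, and average over the times. This gives
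\begin{equation}
Wu(z)\leq C\iint u(\Phi_{z,y}(s))\,ds\,dy.\label{flows}
\end{equation}
Here $s\in[-\delta,\delta]^{k}$, $k\leq n^{2}N$, and $\Phi_{z,y}(s)$ is the result of applying to $z$ the flows $\exp(s_{a}X_{j_{a}})$, $a=1,\dots,k$, interspersed with translations of size $O(\delta)$. All these maps are $C^{n+1}$ and preserve $w_{J}$.

Consider a group of $n-1$ consecutive blocks, entered at a point $z'$, and a unit vector $\xi\in\Delta_{J}(z')$. For an index $a$ of this group let $Y_{a}$ be the pull-back of $X_{j_{a}}$ to $z'$ under the preceding maps of the group. If $a_{1}<\dots<a_{l}$, then at $s=0$, $y=0$ we have
\[
\partial_{s_{a_{1}}}\cdots\partial_{s_{a_{l-1}}}Y_{a_{l}}=[X_{j_{a_{1}}},[X_{j_{a_{2}}},\dots,X_{j_{a_{l}}}]\dots](z').
\]
Every bracket of length at most $n-1$ arises in this way, and these span $\Delta_{J}$. By continuity, if $\delta$ is small, then for each $z',\xi,y$ one of the functions $\langle\xi,Y_{a}\rangle$ has an $s$-derivative of order at most $n-2$ whose modulus is at least $c$ on the whole cube.

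If $g$ is bounded in $C^{2}$, the set where $|g|\leq\lambda^{3}$ and $|\partial_{s_{a}}g|\geq\lambda$ has measure at most $C\lambda$. Indeed, it meets each segment of length $c\lambda$ parallel to the $s_{a}$-axis in length at most $4\lambda^{2}$. Applying this to successive derivatives, we see that $\max_{a}|\langle\xi,Y_{a}\rangle|\geq\lambda$ outside a set of times of measure $C\lambda^{\gamma}$, where $\gamma=3^{-n}$ and $0<\lambda<1$.

We use this for $d=\dim\Delta_{J}$ successive groups. In each, $\xi$ is chosen orthogonal to the images at $z'$ of the vectors $Y_{a}$ selected in the earlier groups. By Fubini's theorem, outside a set of measure $C\lambda^{\gamma}$ some $d\times d$ minor of $\partial_{s}(y_{J}\circ\Phi_{z,y})$ has modulus at least $c\lambda^{n}$. Divide the domain of $s$ into cubes of side $c'\lambda^{n}$, with $c'$ small. On a cube containing such a point the minor remains comparably large, and the map is injective in the corresponding $d$ variables. A change of variables in (\ref{flows}) now gives, for $B\subset U$,
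\[
W1_{B}\leq C\lambda^{\gamma}+C\lambda^{-n(k+1)}A_{J}1_{B}.
\]
Hence $W1_{B}\leq C(A_{J}1_{B})^{\beta}$ with $\beta=\beta(n,N)>0$.

Fix an integer $p>1/\beta$. Then $W$ maps $L_{p}(\mu_{t})$ to $L_{\infty}(\mu_{t})$, uniformly in $t$. So does $W^{\ast}$, which is the reversed word. By duality and interpolation $W$ maps $L_{a}$ to $L_{b}$ whenever $1/a-1/b=1/p$. A product of $p$ such words therefore maps $L_{1}$ to $L_{\infty}$, and we take $M=pn^{2}$.
\end{proof}

\medskip
All words below have length bounded in terms of $n$ and $N$, and $U$ is taken so small that Lemma \ref{chain} applies to them.

For $S\subset U$ and $\theta>0$ let $H_{J,\theta}(S)$ be the smallest set $B\supset S$ such that $A_{I}1_{B}\leq\theta$ outside $B$ for all non-empty $I\subset J$. It is the union of the sets
\begin{equation}
B_{0}=S,\qquad B_{m+1}=B_{m}\cup\bigcup_{I\subset J}\{A_{I}1_{B_{m}}>\theta\}.\label{stages}
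\end{equation}
The operation $H_{J,\theta}$ commutes with increasing unions.

\begin{lemma}
\label{hull} If $B=H_{J,\theta}(S)$, then $A_{J}1_{B}\leq C_{\theta}A_{J}1_{S}$. In particular, $|B|\leq C_{\theta}|S|$.
\end{lemma}

\begin{proof}
Constants may depend on $\theta$. We show by induction on $J$ that $1_{B}\leq CK1_{S}$, where $K$ is a sum of $J$-words of length bounded in terms of $n$ and $N$. For empty $J$ we have $B=S$. Let $j\in J$ and $S'=\bigcup_{j\in I\subset J}\{A_{I}1_{B_{m}}>\theta\}$. By (\ref{stages}), $B_{m}\subset H_{J\setminus\{j\},\theta}(S\cup S')$, and so
\[
1_{B_{m}}\leq CK_{j}\Big(1_{S}+\sum_{j\in I\subset J}A_{I}1_{B_{m}}\Big),
\]
with $K_{j}$ given by the induction hypothesis. Substitute these inequalities into one another, running $M$ times through all $j\in J$. Every word which then acts on $1_{B_{m}}$ has $M$ blocks, whence
\[
1_{B_{m}}\leq CK1_{S}+C_{1}A_{J}1_{B_{m}}.
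\]
On a $J$-leaf with $\mu_{t}(B_{m})\leq1/(2C_{1})$ it follows that $1_{B_{m}}\leq2CK1_{S}$, and then (\ref{stages}) gives $\mu_{t}(B_{m+1})\leq C_{2}\mu_{t}(S)$, with $C_{2}\geq1$ independent of $m$. So on leaves with $\mu_{t}(S)\leq1/(2C_{1}C_{2})$ induction on $m$ yields $1_{B}\leq2CK1_{S}$. On the remaining leaves $1_{B}\leq2C_{1}C_{2}A_{J}1_{S}$.
\end{proof}

\medskip
For a bounded operator $T$ between Hilbert spaces let $V(T,b)$ be the spectral subspace of $(T^{\ast}T)^{1/2}$ belonging to the open interval $(0,b)$. Put
\[
\rho(T,b)=\dim V(T,b),\qquad\sigma(T)=\inf\{\|Th\|:h\perp\ker T,\ \|h\|=1\},
\]
with $\sigma(0)=\infty$.

\begin{lemma}
\label{hilb} Let $T_{1}$ take values in an $L_{2}$ space and let $T_{2}=1_{G}T_{1}$ for some set $G$. Suppose that $\|T_{1}h\|\leq\|T_{2}h\|+\varepsilon\|h\|$ for all $h\perp\ker T_{2}$.

\noindent(i) If $b\geq\varepsilon$, then $\rho(T_{2},b)\leq\rho(T_{1},2b)$.

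\noindent(ii) If $b\geq4\varepsilon$ and the four numbers $\rho(T_{i},b/4)$, $\rho(T_{i},b)$ are equal, finite and positive, then $\sigma(T_{2})\leq2\sigma(T_{1})$.

\noindent(iii) If, in addition to the assumptions of (ii), $\|\psi-1_{G}\psi\|\leq\kappa\|\psi\|$ for all $\psi\in T_{1}V(T_{1},b)$, where $4\kappa(1+\|T_{1}\|/b)\leq1$, then $\sigma(T_{1})\leq2\sigma(T_{2})$.
\end{lemma}

\begin{proof}
A non-zero $h\in V(T_{2},b)$ is orthogonal to $\ker T_{1}\subset\ker T_{2}$ and satisfies $\|T_{1}h\|<2b\|h\|$. Its projection on $V(T_{1},2b)$ is therefore non-zero, which proves (i).

For (ii) let $P_{i}$ be the projection on $V_{i}=V(T_{i},b)=V(T_{i},b/4)$. If $h\in V_{2}$, then $\|T_{1}h\|\leq b\|h\|/2$, so $\|P_{1}h\|\geq\|h\|/2$. As the dimensions agree, the adjoint map $P_{2}:V_{1}\rightarrow V_{2}$ is bijective and has the same lower bound. For a unit vector $v\in V_{1}$ with $\|T_{1}v\|=\sigma(T_{1})$ we obtain
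\[
\sigma(T_{2})/2\leq\|T_{2}P_{2}v\|\leq\|T_{2}v\|\leq\sigma(T_{1}).
\]

For (iii) take a unit vector $h\in V_{2}$ with $\|T_{2}h\|=\sigma(T_{2})$ and $v\in V_{1}$ with $P_{2}v=h$. Put $\psi=T_{1}v$, so that $\|\psi\|\geq\sigma(T_{1})$. Let $u$ be the component of $v$ orthogonal to $\ker T_{2}+V_{2}$. Then $\|u\|\leq\|\psi\|/b$, $T_{2}(v-u)=T_{2}h$ and $\|T_{1}^{\ast}\psi\|\leq b\|\psi\|/4$. Splitting the inner product over $G$ and its complement, we find
\[
\tfrac{3}{4}\|\psi\|^{2}\leq\langle T_{1}(v-u),\psi\rangle\leq\sigma(T_{2})\|\psi\|+\kappa(1+\|T_{1}\|/b)\|\psi\|^{2},
\]
and (iii) follows.
\end{proof}

\medskip
Now let $p_{1},\dots,p_{N}$ be bounded functions on $U$ and let $E_{0}\subset U$ be compact, with $|E_{0}|>0$. Choose $\eta>0$ so that $A_{j}1\geq\eta$ on $E_{0}$ for all $j$. The operator
\[
\Pi_{j}u=1_{\{A_{j}1\geq\eta\}}\,A_{j}u/A_{j}1
\]
is an orthogonal projection in $L_{2}(U)$, and its values are functions of $q_{j}$. On $L_{2}(U)^{N}$ let $\pi_{j}$ apply $\Pi_{j}$ to the $j$th component and annihilate the others. For $G\subset E_{0}$ put
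\[
T_{J,G}h=1_{G}\sum_{j\in J}p_{j}\Pi_{j}h_{j}.
\]

A \emph{$J$-elementary} operator is either multiplication by a bounded function or an integral operator along the $I$-leaves, $I\subset J$, with a bounded kernel. Let $\mathcal{R}_{J}$ consist of the matrices whose entries are finite sums of products of such operators. A family lies \emph{uniformly} in $\mathcal{R}_{J}$ if the multipliers and kernels have a common bound, and the numbers of terms and factors are bounded in terms of $n$ and $N$.

We say that $G\subset E$ is \emph{$(J,\theta)$-close} to $E$ if $A_{I}1_{E\setminus G}\leq\theta$ on $G$ for every non-empty $I\subset J$. In other words, each leaf loses either little or everything. For example, $E\setminus H_{J,\theta}(S)$ is $(J,\theta)$-close to $E$. The parameters $\theta$ add when close sets are intersected, and when one passes to a close subset of a close subset.

\begin{lemma}
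\label{inverse} There are $E\subset E_{0}$ with $|E|>0$ and $\theta>0$ such that the following holds for every $J$. For all $G$ which are $(J,\theta)$-close to $E$ there are operators $\Xi_{J,G}$, uniformly in $\mathcal{R}_{J}$ and involving only the components in $J$, with
\begin{equation}
T\,\Xi_{J,G}\,T^{\ast}T=T,\qquad T=T_{J,G}.\label{geninv}
\end{equation}
\end{lemma}

\begin{proof}
We treat the sets $J$ in order of increasing cardinality, starting from $E=E_{0}$ and $\Xi_{\emptyset,G}=0$. Suppose that $(E,\theta)$ serves for all sets preceding $J$. It is enough to find a pair $(E',\theta')$ which serves for $J$, where $|E'|>0$, $\theta'\leq\theta/4$ and $E'$ is $(\mathcal{N},3\theta/4)$-close to $E$; this pair also serves for the preceding sets. Let $\mathcal{E}$ be the family of sets $(J,\theta)$-close to $E$. It is stable under patching: we may use different members on countably many disjoint collections of $J$-leaves. For $G\in\mathcal{E}$ let $\rho_{t}(G,b)$ and $\sigma_{t}(G)$ refer to $T_{J,G}$ on the $J$-leaf $t$.

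\emph{Step 1: there are boundedly many small singular values.} Let $G\in\mathcal{E}$, $T=T_{J,G}$ and $P=T^{\ast}T$. For $j\in J$ write $\Xi_{j}=\Xi_{J\setminus\{j\},G}$ and $Z_{j}=(1-\Xi_{j}P)\pi_{j}$. By (\ref{geninv}) for $J\setminus\{j\}$, the operator $1-T\Xi_{j}T^{\ast}$ annihilates the range of $T-T\pi_{j}$, so
\[
TZ_{j}=(1-T\Xi_{j}T^{\ast})T.
\]
Consequently $Z=(\prod_{j\in J}Z_{j})^{M}$ satisfies
\begin{equation}
TZ=T(1-\Lambda P)\label{param}
\end{equation}
with $\Lambda$ uniformly in $\mathcal{R}_{J}$. Because of the factors $\pi_{j}$, the entries of $Z$ are dominated by sums of words with $M$ blocks. By Lemma \ref{chain}, $Z$ has a uniformly bounded kernel along the $J$-leaves.

On a leaf, (\ref{param}) gives $\|h\|\leq\|Zh\|+C\|Th\|$ for $h\perp\ker T$. Hence $\|Zh\|\geq\|h\|/2$ on $V(T,c_{0})$, where $c_{0}=1/(2C)$. Since the Hilbert--Schmidt norm of $Z$ is uniformly bounded, there is a positive integer $D$ such that
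\begin{equation}
\rho_{t}(G,c_{0})\leq D\qquad(G\in\mathcal{E}).\label{count}
\end{equation}
In particular $\sigma_{t}(G)>0$.

Suppose for the moment that $\sigma_{t}(G)\geq c$ for all $t$. Let $\Gamma$ be the inverse of $P$ on $(\ker T)^{\perp}$, extended by zero. Then $Z\Gamma Z^{\ast}$ maps $L_{1}$ to $L_{\infty}$ on each leaf, uniformly, and so has a bounded kernel. Put
\[
\Xi=\Lambda+Z\Lambda^{\ast}+Z\Gamma Z^{\ast}.
\]
From $PZ=(1-P\Lambda)P$ and its adjoint we get $PZ\Gamma Z^{\ast}P=PZ(1-\Lambda^{\ast}P)$. Thus $P\Xi P=P$, which is equivalent to (\ref{geninv}). It remains to secure a lower bound for $\sigma_{t}(G)$ independent of $t$ and $G$.

\emph{Step 2: their number can be made stable.} Put $b_{r}=8^{r-D}c_{0}$ for $0\leq r\leq D$. Let $G_{2}\subset G_{1}$ belong to $\mathcal{E}$. If $h\perp\ker T_{J,G_{2}}$, then $h_{j}=\Pi_{j}h_{j}$, and $h_{j}$ vanishes on the $j$-leaves which meet $G_{2}$ in measure zero. On the other $j$-leaves $G_{1}\setminus G_{2}$ has measure at most $\theta$. Hence, on each $J$-leaf,
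\[
\|(T_{J,G_{1}}-T_{J,G_{2}})h\|\leq C\theta^{1/2}\|h\|.
\]
Decreasing $\theta$ does not affect $c_{0}$ or $D$. We may therefore suppose that Lemma \ref{hilb} applies to all such pairs, with $\varepsilon=b_{0}$.

Let $\delta>0$. We construct increasing sets $S_{i}$ and integer-valued functions $r_{i}(t)\geq0$, $i\geq1$, such that, with $E_{i}=E\setminus H_{\mathcal{N},\theta/2}(S_{i})$,
\begin{equation}
\rho_{t}(G,b_{r_{i}(t)})\leq r_{i}(t)\qquad(G\in\mathcal{E},\ G\subset E_{i}).\label{invariant}
\end{equation}
By (\ref{count}) we may start with $S_{1}=\emptyset$ and $r_{1}=D$. Consider those sets $Y$ of leaves with $r_{i}\geq1$ for which some $G\in\mathcal{E}$, $G\subset E_{i}$, satisfies
\[
\mu_{t}(E_{i}\setminus G)\leq\delta,\qquad\rho_{t}(G,2b_{r_{i}(t)-1})\leq r_{i}(t)-1\qquad(t\in Y).
\]
By patching there is a largest such set $Y_{i}$, up to a null set. With the corresponding $G$, put
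\[
S_{i+1}=S_{i}\cup\big((E_{i}\setminus G)\cap w_{J}^{-1}(Y_{i})\big),\qquad r_{i+1}=r_{i}-1_{Y_{i}}.
\]
Lemma \ref{hilb}(i) shows that (\ref{invariant}) persists.

Each leaf is treated at most $D$ times, so $|\bigcup S_{i}|\leq CD\delta$. By Lemma \ref{hull} we can fix $\delta$ so that $E_{\infty}=\bigcap E_{i}$ has positive measure. This set is $(\mathcal{N},\theta/2)$-close to $E$. Let $r=r(t)=\lim r_{i}(t)$, and let $G\in\mathcal{E}$, $G\subset E_{\infty}$. If $r=0$, then $\sigma_{t}(G)\geq b_{0}$. If $r\geq1$ and $\mu_{t}(E_{\infty}\setminus G)\leq\delta/2$, then
\begin{equation}
\rho_{t}(G,b_{r}/4)=\rho_{t}(G,b_{r})=r.\label{gap}
\end{equation}
Indeed, both numbers are at most $r$ by (\ref{invariant}). As $b_{r}/4=2b_{r-1}$, a strict inequality would place $t$ in $Y_{i}$ for all large $i$.

\emph{Step 3: the uniform bound.} Fix $\kappa>0$ so small that the condition on $\kappa$ in Lemma \ref{hilb}(iii) holds for all our operators and all $b\geq b_{0}$. Choose $0<\theta_{1}\leq\min(\theta,\delta)/4$ such that
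\[
C_{\theta/4}\cdot2D\theta_{1}/\kappa^{2}\leq\delta/4,
\]
where $C_{\theta/4}$ comes from Lemma \ref{hull}. Let $\sigma_{\ast}(t)$ be the essential infimum of the functions $\sigma_{t}(G)$, taken over all $G$ which are $(J,\theta_{1})$-close to $E_{\infty}$. We claim that $\sigma_{\ast}>0$ almost everywhere.

If not, patching gives a set $Y$ of leaves, of positive measure, and such sets $G_{\nu}$ with $\sigma_{t}(G_{\nu})\leq1/\nu$ on $Y$. On $Y$ we have $r\geq1$ and $\mu_{t}(E_{\infty}\setminus G_{\nu})\leq\theta_{1}$. Passing to a subsequence, let $1_{E_{\infty}\setminus G_{\nu}}\rightarrow g$ weak$^{\ast}$ in $L_{\infty}(U)$. Then $\int g\,d\mu_{t}\leq\theta_{1}$ on $Y$. Put
\[
G_{\ast}=E_{\infty}\setminus H_{J,\theta/4}\big(\{g>\kappa^{2}/(2D)\}\big).
\]
By Lemma \ref{hull}, $\mu_{t}(E_{\infty}\setminus G_{\ast})\leq\delta/4$ on $Y$. The sets $G_{\nu}$, $G_{\ast}$ and $G_{\ast}\cap G_{\nu}$ thus belong to $\mathcal{E}$ and satisfy (\ref{gap}) on $Y$.

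On each leaf of $Y$ let $k$ be the sum of the squares of an orthonormal basis of $TV(T,b_{r})$, where $T=T_{J,G_{\ast}}$. Then $\int k\,d\mu_{t}\leq D$, and
\[
\lim_{\nu}\int_{Y}\int_{G_{\ast}\setminus G_{\nu}}k\,d\mu_{t}\,dt=\int_{Y}\int_{G_{\ast}}kg\,d\mu_{t}\,dt\leq\frac{\kappa^{2}}{2}\int_{Y}dt.
\]
By Fatou's lemma, for a set of $t\in Y$ of positive measure the inner integral on the left is less than $\kappa^{2}$ for infinitely many $\nu$. For these $t$ and $\nu$, parts (iii) and (ii) of Lemma \ref{hilb} give
\[
\sigma_{t}(G_{\ast})\leq2\sigma_{t}(G_{\ast}\cap G_{\nu})\leq4\sigma_{t}(G_{\nu})\leq4/\nu.
\]
This contradicts $\sigma_{t}(G_{\ast})>0$, and the claim is proved.

Finally put $\theta'=\theta_{1}/2$ and $E'=E_{\infty}\setminus H_{\mathcal{N},\theta'}(\{\sigma_{\ast}\circ w_{J}<c\})$. For small $c>0$, Lemma \ref{hull} gives $|E'|>0$. Every $G$ which is $(J,\theta')$-close to $E'$ has $\sigma_{t}(G)\geq c$ on all leaves, and Step 1 completes the proof.
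\end{proof}

\medskip
We next collect some properties of $W^{2,1}$. Part (ii) is an instance of the functional calculus in that space; compare \cite{Bou}.

\begin{lemma}
\label{sob} (i) If $u,v\in C_{c}^{2}$, then
\[
\|\nabla u\|_{2}^{2}\leq C\|u\|_{\infty}\|u\|_{2,1},\qquad\|uv\|_{2,1}\leq C\big(\|u\|_{\infty}\|v\|_{2,1}+\|u\|_{2,1}\|v\|_{\infty}\big).
\]

\noindent(ii) Let $\tau\in C^{\infty}(\mathbb{R})$ be such that $\tau(s)=s$ for $|s|\leq2$ and $\tau'$ has compact support. Then $\|a\tau(u/a)\|_{2,1}\leq C\|u\|_{2,1}$ for all $a>0$ and $u\in C_{c}^{2}$.

\noindent(iii) The tame functions form an algebra which contains $C^{2}$ and is contained in $W_{\mathrm{loc}}^{1,2}$. If $g$ is tame and $q$ is a $C^{2}$ submersion, then $g\circ q$ is tame.
\end{lemma}

\begin{proof}
Part (i) follows from $\int|\nabla u|^{2}=-\int u\Delta u$, the Leibniz rule and the Cauchy--Schwarz inequality. In (ii) only the term containing $\tau''$ needs attention. The function $\Theta(s)=\int_{0}^{s}|\tau''|$ is bounded, and
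\[
\int a^{-1}|\tau''(u/a)|\,|\nabla u|^{2}=-\int\Theta(u/a)\Delta u.
\]
As for (iii), products are covered by (i) and compositions by a change of variables. Moreover (\ref{tame}) and (i) give $\|\nabla(u_{a}-u_{a/2})\|_{2}\leq Ca^{1/4}$, which is summable over dyadic $a$.
\end{proof}

\begin{lemma}
\label{lift} Let $(q_{j})$ be a regular family on $\Omega$ and let $p_{1},\dots,p_{N},F$ be tame on $\Omega$. Suppose that the equation
\[
L\varphi:=\sum_{j=1}^{N}p_{j}\,\varphi_{j}\circ q_{j}=F
\]
holds on a set $S$ of positive measure for some measurable $\varphi_{j}$. Then there are tame functions $g_{j}$ on $\mathbb{R}^{n-1}$ such that $Lg=F$ on a subset of $S$ of positive measure.
\end{lemma}

\begin{proof}
Let $z_{0}$ be a density point of $S$, and choose a compact set $E_{0}\subset S\cap U$ of positive measure on which the $\varphi_{j}\circ q_{j}$ are bounded. After truncation, the use of a cut-off function and normalisation, we may suppose that $\varphi$ is bounded, that $p_{j}$ and $F$ have compact support in $U$, and that $|F|\leq1$; the equation still holds on $E_{0}$. Take $(E,\theta_{0})$ from Lemma \ref{inverse}. For $G$ which is $(\mathcal{N},\theta_{0})$-close to $E$ put
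\[
\Psi_{G}=\Big(\sum_{j}\pi_{j}\Big)\Xi_{\mathcal{N},G}\,T_{\mathcal{N},G}^{\ast}.
\]
We regard the $j$th component of $\Psi_{G}u$ as a function of $q_{j}$. Then
\begin{equation}
\|\Psi_{G}u\|_{\infty}\leq C\|1_{G}u\|_{\infty},\qquad L\Psi_{G}Lh=Lh\ \text{ on }G\label{right}
\end{equation}
for all bounded $u$ and $h$. Let $0<\theta<\min(\theta_{0},1)$, to be fixed later. Constants not marked with $\theta$ are independent of it.

\emph{Smoothing the inverse.} Write the kernel of each elementary factor of $\Psi_{E}$ in leaf coordinates, with respect to $dy_{I}$. Replace each kernel and multiplier by one which is smooth in these coordinates, is compactly supported over $U$, has the same bound, and is close to it in $L_{1}$. In the leftmost factors $\Pi_{j}$ we use instead kernels which depend only on $q_{j}$ and the variable of integration. This produces an operator $\widetilde{\Psi}:C_{c}^{2}(U)\rightarrow C_{c}^{2}(\mathbb{R}^{n-1})^{N}$ with
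\begin{equation}
\|\widetilde{\Psi}u\|_{\infty}\leq C\|u\|_{\infty},\qquad\|\widetilde{\Psi}u\|_{2,1}\leq C\|u\|_{2,1}+C_{\theta}\|u\|_{\infty}.\label{smooth}
\end{equation}
To see this, differentiate one factor $\int k(t,y,y')u(t,y')\,dy'$ twice. The terms containing second derivatives of $u$ involve only the bound for $k$. The others contribute $C_{\theta}(\|u\|_{\infty}+\|\nabla u\|_{1})$, which by Lemma \ref{sob}(i) is at most $\|u\|_{2,1}+C_{\theta}'\|u\|_{\infty}$. Multipliers are treated in the same way.

Let $S_{\theta}$ be the set of points of $U$ at which the error in some multiplier, or the $L_{1}(dy')$ error in some kernel, exceeds $\theta$. By Lemma \ref{hull} the approximations can be chosen so that $B=H_{\mathcal{N},\theta}(S_{\theta})$ has measure less than $|E|$. Put $G=E\setminus B$. Since $A_{I}1_{B}\leq\theta$ outside $B$, comparison of the two operators factor by factor shows that
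\begin{equation}
|\Psi_{E}u-\widetilde{\Psi}\widetilde{u}|\leq C\theta a\quad\text{outside }B\label{compare}
\end{equation}
whenever $|u|,|\widetilde{u}|\leq a$ on $U$ and $|u-\widetilde{u}|\leq\theta a$ outside $B$.

\emph{The iteration.} Let $\varepsilon=C_{1}\theta\leq1/2$, with $C_{1}$ specified below. Starting from $g^{0}=0$, we construct $g^{m}\in C_{c}^{2}(\mathbb{R}^{n-1})^{N}$ such that
\[
|F-Lg^{m}|\leq\varepsilon^{m}\ \text{ on }G,\qquad\|g^{m+1}-g^{m}\|_{\infty}\leq C\varepsilon^{m}.
\]
In particular $\|g^{m}\|_{\infty}\leq2C$. Given $g^{m}$, put $a=\varepsilon^{m}$ and $R=F-Lg^{m}$. Let $R'$ be obtained from $R$ by replacing $F$ and the $p_{j}$ by their approximants (\ref{tame}) of accuracy $\theta a$, and set
\[
\widetilde{u}=a\tau(R'/a),\qquad g^{m+1}=g^{m}+\widetilde{\Psi}\widetilde{u}.
\]
Then $|\widetilde{u}|\leq Ca$ everywhere and, if $\theta$ is small, $|\widetilde{u}-R|\leq C\theta a$ on $G$.

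Define $u=L\Psi_{G}R$ on $E$ and $u=\widetilde{u}$ elsewhere. Since $R=L(\varphi-g^{m})$ on $E$, (\ref{right}) shows that $|u|\leq Ca$, that $u=R$ on $G$, and that $L\Psi_{E}u=u$ on $E$. So (\ref{compare}) applies, with $Ca$ in place of $a$, and on $G$ we have
\[
|F-Lg^{m+1}|=|L(\Psi_{E}u-\widetilde{\Psi}\widetilde{u})|\leq C_{1}\theta a=\varepsilon^{m+1}.
\]
This determines $C_{1}$ and completes the construction.

By Lemma \ref{sob} and (\ref{smooth}),
\[
\|g^{m+1}\|_{2,1}\leq C_{2}\|g^{m}\|_{2,1}+C_{\theta}\varepsilon^{-m/2}.
\]
Since $C_{1}$ and $C_{2}$ do not depend on $\theta$, we can fix $\theta$ so that $2C_{2}\leq\varepsilon^{-1/2}$. Then $\|g^{m}\|_{2,1}\leq C_{\theta}'\varepsilon^{-m/2}$. The uniform limit $g$ satisfies $\|g-g^{m}\|_{\infty}\leq C\varepsilon^{m}$, so it is tame, and $Lg=F$ on $G$.
\end{proof}

\section{The main results}

\begin{theorem}
\label{main} For all $n\geq3$ and $N\geq1$ there is an integer $r(n,N)$ with the following property. Let $\Omega\subset\mathbb{R}^{n}$ be open and non-empty, and let $f\in C^{\infty}(\Omega)$ be a superposition of $N$ functions of $n-1$ variables of class $C^{2n}$. Then there is a non-zero polynomial $Q$ with integer coefficients such that
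\begin{equation}
Q\big((\partial^{\alpha}f)_{|\alpha|\leq r(n,N)}\big)=0\label{pde}
\end{equation}
on a set of positive measure. If $f$ is analytic and $\Omega$ is connected, then (\ref{pde}) holds throughout $\Omega$.
\end{theorem}

\begin{proof}
Write $u_{n+i}=g_{i}\circ q_{i}$ as in Section 2.1. On a smaller open set each $q_{i}$ has constant rank, so $u_{n+i}$ is locally a $C^{2n}$ function of some components of $q_{i}$ with independent gradients. Adjoining coordinate functions and shrinking $\Omega$ again, we may suppose that the $q_{i}$ form a regular family of submersions into $\mathbb{R}^{n-1}$.

A function \emph{of type $j$} is one of the form $g\circ q_{j}$ with $g$ tame. By the chain rule, the first derivatives of $q_{1},\dots,q_{i}$ are integer polynomials in the functions $(\partial_{b}g_{j})\circ q_{j}$, $j<i$, which have types less than $i$. The same is true of the coefficients of $X_{i}$.

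We prove the following assertion by downward induction on $i$.

\medskip
\noindent$(\mathrm{P}_{i})$ \emph{There is a finite list $h=(h_{a})$ of functions of types at most $i$ such that, for all $z$ in a set of positive measure, the real numbers $\partial^{\alpha}f(z)$, $|\alpha|\leq r_{i}$, are algebraically dependent over $\mathbb{Q}(h(z))$. The number $r_{i}$ and the length of the list are bounded in terms of $n$ and $N$.}
\medskip

As $f$ has type $N$, assertion $(\mathrm{P}_{N})$ is trivial. In $(\mathrm{P}_{0})$ the list is empty, and since there are only countably many integer polynomials, $(\mathrm{P}_{0})$ implies the theorem.

Assume $(\mathrm{P}_{i})$. At each point in question take the least $r$ for which the derivatives of order at most $r$ are dependent, choose a relation of least degree, and clear denominators. By countability, one integer polynomial $Q_{0}$ serves on a set of positive measure. Its variables are $y_{\alpha}$, $|\alpha|\leq r$, and variables $\eta_{a}$ standing for the $h_{a}$. On this set $Q_{0}((\partial^{\alpha}f),h)=0$, and by minimality the \emph{symbol}
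\[
s_{0}(z,\zeta)=\sum_{|\alpha|=r}\frac{\partial Q_{0}}{\partial y_{\alpha}}\,\zeta^{\alpha},
\]
with coefficients evaluated at $z$, is a non-zero polynomial in $\zeta\in\mathbb{R}^{n}$. Let $c_{1},\dots,c_{d}$ be the members of the list which have type $i$, and write the others as $h_{a}=\varphi_{a}\circ q_{j(a)}$, $j(a)<i$.

The function $Q_{0}((\partial^{\alpha}f),h)$ lies in $W_{\mathrm{loc}}^{1,2}$, so its gradient vanishes almost everywhere on its zero set. Apply $X_{i}=\sum\xi_{\nu}\partial_{\nu}$, which annihilates $c_{1},\dots,c_{d}$. On our set this gives
\begin{equation}
\sum_{\alpha,\nu}\frac{\partial Q_{0}}{\partial y_{\alpha}}\,\xi_{\nu}\,\partial_{\nu}\partial^{\alpha}f+\sum_{a:\,j(a)<i}\ \sum_{b=1}^{n-1}\frac{\partial Q_{0}}{\partial\eta_{a}}\,(X_{i}q_{j(a),b})\,(\partial_{b}\varphi_{a})\circ q_{j(a)}=0.\label{diff}
\end{equation}
Here $q_{j,b}$ is the $b$th component of $q_{j}$. The measurable functions $\partial_{b}\varphi_{a}$ enter (\ref{diff}) linearly, and everything else in it is tame. By Lemma \ref{lift}, with the $q_{j}$ repeated as needed, we may replace the $\partial_{b}\varphi_{a}$ by tame functions so that (\ref{diff}) still holds on a subset of positive measure.

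The result is an integer polynomial relation $Q_{1}=0$ between the derivatives of $f$ of order at most $r+1$, finitely many functions of types less than $i$, and \emph{the same} $c_{1},\dots,c_{d}$. Derivatives of order $r+1$ occur only in the first sum of (\ref{diff}), so the symbol of $Q_{1}$ is $(\xi\cdot\zeta)s_{0}$.

Repeating this step, we obtain relations $Q_{0},\dots,Q_{d}$ valid on a common set of positive measure. The relation $Q_{k}$ has order $r+k$ and non-zero symbol $(\xi\cdot\zeta)^{k}s_{0}$. Hence their gradients with respect to the $y_{\alpha}$ are linearly independent at each point $z$ of this set.

Let $h'$ list all functions of types less than $i$ which have appeared. Put $K=\mathbb{Q}(h'(z))$ and $K'=K(c_{1}(z),\dots,c_{d}(z))$, and let $y\in\mathbb{R}^{m}$ be the vector of all $\partial^{\alpha}f(z)$ with $|\alpha|\leq r+d$. In characteristic zero, the transcendence degree of $K'(y)$ over $K'$ is the dimension of the space of $K'$-derivations of $K'(y)$. Such a derivation is determined by its values at $y$, and these satisfy $d+1$ independent linear equations. So the degree is at most $m-d-1$. The transcendence degree of $K(y)$ over $K$ is therefore at most $m-1$, which means that the components of $y$ are dependent over $K$.

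Each of the $d$ steps increases the length of the list from $l$ to at most $nl+nN$. The required bounds follow, and $(\mathrm{P}_{i-1})$ is proved.
\end{proof}

\begin{theorem}
\label{example} Let $n\geq3$.

\noindent(i) Assign distinct primes $p_{\alpha}$ to the multi-indices $\alpha$. The entire function
\[
f(x)=\sum_{\alpha}e^{-\sqrt{p_{\alpha}}}\,\frac{x^{\alpha}}{\alpha!}
\]
is not, on any non-empty open subset of $\mathbb{R}^{n}$, a finite superposition of $C^{2n}$ functions of $n-1$ variables.

\noindent(ii) A polynomial in $n$ variables of degree $r(n,N)$, all of whose coefficients together are algebraically independent over $\mathbb{Q}$, is not a superposition of $N$ such functions on any non-empty open set.
\end{theorem}

\begin{proof}
A representation on some open set would give an equation (\ref{pde}), which by analyticity would hold at the origin. But the derivatives at the origin which occur in it are algebraically independent. In (ii) this is the hypothesis. In (i) it follows from the Lindemann--Weierstrass theorem, because square roots of distinct primes are linearly independent over $\mathbb{Q}$.
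\end{proof}

\medskip
We end with the corresponding statement for linear superpositions.

\begin{theorem}
\label{linear} Let $p_{1},\dots,p_{N}$ be continuous on a non-empty open set $\Omega\subset\mathbb{R}^{n}$ and let $q_{j}:\Omega\rightarrow\mathbb{R}^{n-1}$ be of class $C^{2n}$. Then the sums $\sum p_{j}\,\varphi_{j}\circ q_{j}$ with $\varphi_{j}\in C(\mathbb{R}^{n-1})$ form a nowhere dense subspace of $C(\Omega)$. In particular, some polynomial is not a locally uniform limit of such sums.
\end{theorem}

\begin{proof}
As in the proof of Theorem \ref{main}, on a smaller open set we may replace the $q_{j}$ by a regular family of submersions through which they factor. Choose $U$ and $\xi\in\mathbb{R}^{n}$ so that $\xi\cdot X_{j}\neq0$ on $\overline{U}$ for all $j$. Take $E$ from Lemma \ref{inverse} and put $T=T_{\mathcal{N},E}$. If the sums were dense in $C(\Omega)$, the range of $T$ would be dense in $L_{2}(E)$, and by (\ref{geninv}) the operator $T\Xi_{\mathcal{N},E}T^{\ast}$ would be the identity there.

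Let $u_{\lambda}=1_{E}\cos(\lambda\xi\cdot x)$. The Riemann--Lebesgue lemma on each $j$-leaf and dominated convergence give $\|T^{\ast}u_{\lambda}\|_{2}\rightarrow0$ as $\lambda\rightarrow\infty$, whereas $\|u_{\lambda}\|_{2}^{2}\rightarrow|E|/2$. This is a contradiction. The closure of the sums is thus a proper closed subspace. It has empty interior and cannot contain all polynomials.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Arn} Arnold, V. I., On functions of three variables, Dokl. Akad. Nauk SSSR \textbf{114} (1957), 679--681.

\bibitem{Bou} Bourdaud, G., Le calcul fonctionnel dans les espaces de Sobolev, Invent. Math. \textbf{104} (1991), 435--446.

\bibitem{CNSW} Christ, M., Nagel, A., Stein, E. M. and Wainger, S., Singular and maximal Radon transforms: analysis and geometry, Ann. of Math. \textbf{150} (1999), 489--577.

\bibitem{EN} Edmunds, D. E. and Netrusov, Yu., Sch\"{u}tt's theorem for vector-valued sequence spaces, J. Approx. Theory \textbf{178} (2014), 13--21.

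\bibitem{FKF} Filom, K., Kording, K. P. and Farhoodi, R., PDE constraints on smooth hierarchical functions computed by neural networks, arXiv:2005.08859.

\bibitem{Fri} Fridman, B. L., Nowhere denseness of the space of linear superpositions of functions of several variables, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{36} (1972).

\bibitem{Hen} Henkin, G. M., Linear superpositions of continuously differentiable functions, Dokl. Akad. Nauk SSSR \textbf{157} (1964), 288--290.

\bibitem{Hil} Hilbert, D., Mathematical problems, Bull. Amer. Math. Soc. \textbf{8} (1902), 437--479.

\bibitem{Jar} J\'{a}rai, A., \textit{Regularity properties of functional equations in several variables}, Springer, New York, 2005.

\bibitem{Kol} Kolmogorov, A. N., On the representation of continuous functions of many variables by superposition of continuous functions of one variable and addition, Dokl. Akad. Nauk SSSR \textbf{114} (1957), 953--956.

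\bibitem{KT} Kolmogorov, A. N. and Tikhomirov, V. M., $\varepsilon$-entropy and $\varepsilon$-capacity of sets in functional spaces, Uspekhi Mat. Nauk \textbf{14} (2) (1959), 3--86.

\bibitem{Ost} Ostrowski, A., \"{U}ber Dirichletsche Reihen und algebraische Differentialgleichungen, Math. Z. \textbf{8} (1920), 241--298.

\bibitem{V1} Vitushkin, A. G., On Hilbert's thirteenth problem, Dokl. Akad. Nauk SSSR \textbf{95} (1954), 701--704.

\bibitem{V2} Vitushkin, A. G., A proof of the existence of analytic functions of several variables not representable by linear superpositions of continuously differentiable functions of fewer variables, Dokl. Akad. Nauk SSSR \textbf{156} (1964), 1258--1261.

\bibitem{V3} Vitushkin, A. G., On Hilbert's thirteenth problem and related questions, Russian Math. Surveys \textbf{59} (2004), 11--25.

\bibitem{VH} Vitushkin, A. G. and Henkin, G. M., Linear superpositions of functions, Russian Math. Surveys \textbf{22} (1967), 77--125.

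\end{thebibliography}
\end{document}
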